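\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Conjecture}{Conjecture}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\hu}{\widehat{\mathfrak{u}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\title[Whittaker periods for lifts to exceptional groups]
{On Ichino--Ikeda type formula of Whittaker periods for lifts
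from unitary groups to exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67, 11F70; Secondary: 11F72, 11L05, 22E57}

\begin{document}
\begin{abstract}
We construct globally generic cuspidal lifts from $\U(5)\times\U(1)^2$ and
$\U(5)\times\U(1)^3$ to quasi-split groups of type $E_6$ and $E_7$, and we prove the
formula for their Whittaker periods predicted by Lapid and Mao. The quadratic extension
is unramified, the cusp form satisfies local conditions, and the lifts are identified at
the split places. For other root systems, including $F_4$ and $E_8$, we prove the same
formula under a hypothesis of strong multiplicity one type. The proof uses a
fundamental lemma of Jacquet--Ye type, which we establish for every root system.
\end{abstract}
\maketitle

\section{Introduction}
Periods of automorphic forms are expected to compute special values of $L$-functions.
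Following Ichino and Ikeda~\cite{II}, Lapid and Mao~\cite{LM15} conjectured that on any
quasi-split group the Whittaker period of a cusp form is given by the adjoint $L$-value
at $1$. This is known for $\GL_n$ \cite{LM15}, and for metaplectic groups under a
condition at the archimedean places \cite{LM17, ILM}. Morimoto~\cite{Mo} proved it for
all quasi-split unitary groups, using the work of Beuzart-Plessis and
Chaudouard~\cite{BPC} on the tempered case. Lapid, Mao and Morimoto~\cite{LMM} treated
symplectic and even orthogonal groups when the archimedean components are tempered.
These proofs rest on automorphic descent, theta correspondence and the Jacquet--Rallis
trace formula, which are tied to classical groups. In this paper we carry Morimoto's
formula from unitary groups to exceptional groups along functorial lifts.

We first recall the conjecture for the groups that concern us. Let $E/F$ be a quadratic
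extension of number fields, with adele rings $\mA_E$ and $\mA$, conjugation
$x\mapsto\bar x$ and quadratic character $\chi_E$. Let $H$ be a split connected
reductive group over $F$ with simply connected derived group. The \emph{unitary form}
$G$ of $H$ is the quasi-split group obtained by twisting $H$ along $E/F$ by the
Chevalley involution. The unitary form of $\GL_n$ is $\U(n)$, that of $E_6$ is
${}^2E_6$, and $G_2$, $F_4$, $E_7$, $E_8$ are their own unitary forms.

For a cusp form $\varphi$ on $G(\mA)$, let $W(\varphi)$ be its Whittaker period and
$(\varphi,\varphi)$ its Petersson norm, both for Tamagawa measures. Let $I_v$ be the
local Whittaker period. If $d_1,d_2,\dots$ are the degrees of the basic invariants of
$H$, we put $\Delta_G^S=\prod_iL^S(d_i,\chi_E^{d_i})$.

\begin{Conjecture}[Conjecture 1.1 in \cite{LM15}]\label{conj}
Let $\phi$ be an elliptic generic Arthur parameter of $G$, with centralizer $C_\phi$ in
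$\widehat G$, and let $\pi$ be the generic cuspidal representation attached to $\phi$.
Then for $\varphi=\otimes\varphi_v\in\pi$ and $S$ large,
\[
\frac{|W(\varphi)|^2}{(\varphi,\varphi)}
=\frac{1}{|C_\phi|}\,\frac{\Delta^S_G}{L^S(1,\phi,\Ad)}
\prod_{v\in S}\frac{I_v(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.
\]
\end{Conjecture}
The statement presupposes Arthur's conjectures. In \cite{LM15} the automorphic quotient
has volume one, and $C_\phi$ is accordingly divided by its intersection with the center
of $\widehat G$.

Fix a non-trivial character $\psi$ of $\mA/F$, an element $\eta\in E^\times$ with
$\bar\eta=-\eta$, and a Hecke character $\Upsilon$ of $E$ extending $\chi_E$. Let $p_0$
be the constant of Theorem~\ref{FL}, taken large enough for $H$ and its Levi subgroups.
Throughout we assume:
\begin{itemize}
\item[(U)] every place of $F$ which does not split in $E$ is finite, of residue
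characteristic greater than $p_0$, and at such a place $\eta$ is a unit and $\psi$,
$\Upsilon$ are unramified.
\end{itemize}
For instance, take primes $\ell_1\ne\ell_2$ which are congruent to $1$ modulo
$8\,p_0!$ and are squares modulo each other, and put $F=\mQ(\sqrt{\ell_1\ell_2})$,
$\eta=\sqrt{\ell_1}$ and $E=F(\eta)$. For each split place $v$ we fix a place $w$ of
$E$ above it, so that $G(F_v)=H(E_w)=H(F_v)$.

Let $P=MU$ be a standard parabolic subgroup of $H$ with
$M\simeq\GL_{n_1}\times\dots\times\GL_{n_k}$. The unitary form of $M$ is
$L=\U(n_1)\times\dots\times\U(n_k)$. Let $A$ be the center of $M$, and put
$W(H,M)=N_H(M)/M$. Choose a character $\lambda_0$ of the maximal torus which pairs to
$1$ with every simple coroot. With the longest Weyl elements $w_0$ and $w_0^M$, we
obtain characters
\[
\nu_H=\lambda_0+w_0\lambda_0,\qquad \nu_M=\lambda_0+w_0^M\lambda_0
\]
of $H$ and $M$. Their difference $\nu_M-\nu_H$ is the sum $2\rho_U$ of the roots in $U$.

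Let $\sigma$ be an irreducible generic cuspidal representation of $L(\mA)$, spherical
at the non-split places. Let $\mathrm{BC}(\sigma)$ be its base change \cite{KK04,KK05}.
We put
\[
\Pi=\mathrm{BC}(\sigma)\otimes(\Upsilon\circ\nu_M),
\]
and we denote the central character of $\Pi$ by $\omega$. We assume:
\begin{itemize}
\item[(R)] at some finite split place $v_1$, the representation $\sigma_{v_1}$ is
supercuspidal and the restriction of $\omega_{w_1}$ to $A(\cO_{w_1})$ has trivial
stabilizer in $W(H,M)$.
\end{itemize}
In particular $\Pi$ is cuspidal. Let $S$ be a finite set of split places, containing
$v_1$ and the archimedean places, outside which $\psi$, $\Upsilon$, $\sigma$ are
unramified and $2\eta$ is a unit. We also include in $S$ a finite place $v_0\neq v_1$
at which $\sigma$ is unramified.

We call an irreducible cuspidal representation $\pi$ of $G(\mA)$ a \emph{lift} of
$\sigma$ if it is spherical outside $S$ and, at every split place $v$, its component is
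the generic constituent (for $v\in S$) or the spherical constituent (for $v\notin S$) of
\begin{equation}\label{locallift}
\Ind_{P(F_v)}^{H(F_v)}\bigl(\sigma_v\otimes(\Upsilon_w\circ2\rho_U)\bigr).
\end{equation}
For $H=\GL_n$ this is the endoscopic lift to $\U(n)$. The adjoint $L$-function of the
lifted parameter is
\[
L^S(s,\sigma,\Ad_G)=L^S(s,\sigma,\Ad)\,L^S(s,\Pi,\hu),
\]
where $\hu$ is the nilradical of the parabolic subalgebra dual to $P$.

Let $\Sigma(\sigma)$ be the set of classes of generic cuspidal representations
$\sigma'$ of $L(\mA)$ which are spherical outside $S$, satisfy
$\sigma'_{v_1}\simeq\sigma_{v_1}$, and give the same constituents of \eqref{locallift}
as $\sigma$. Fix non-zero vectors $\varphi_v$ in these constituents for $v\in S$. For
a lift $\pi$, let $\varphi_\pi\in\pi$ be the product of $\otimes_{v\in S}\varphi_v$
with a spherical vector. The formula we prove is
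\begin{equation}\label{main}
\sum_{\pi}\frac{|W(\varphi_\pi)|^2}{(\varphi_\pi,\varphi_\pi)}
=2^{-k}\sum_{\sigma'\in\Sigma(\sigma)}\frac{\Delta_G^S}{L^S(1,\sigma',\Ad_G)}
\prod_{v\in S}\frac{I_v(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v},
\end{equation}
where $\pi$ runs over the lifts of $\sigma$ in an orthogonal decomposition of the
cuspidal spectrum. Both sums turn out to be finite.

\begin{theorem}\label{thm1}
Let $H^+$ be split and simply connected of type $E_7$ (resp.\ $E_8$). Let $H$ be its
Levi subgroup of type $E_6$ (resp.\ $E_7$), and let $M\subset H$ be of type $A_4$. Thus
$G$ is isogenous to ${}^2E_6\times\U(1)$ (resp.\ $E_7\times\U(1)$), and
$L=\U(5)\times\U(1)^2$ (resp.\ $\U(5)\times\U(1)^3$). Assume {\rm(U)} and {\rm(R)}, and
that $\omega_{w_1}$ is in general position (Definition~\ref{gp}). Then $\sigma$ has a
globally generic cuspidal lift to $G(\mA)$, and \eqref{main} holds.
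\end{theorem}

If $\sigma_{v_1}$ is supercuspidal, the conditions on $\omega_{w_1}$ hold after
twisting $\sigma$ by a suitable character (Remark~\ref{twist}). No temperedness is
assumed.

To state the result for arbitrary $H$, consider a Levi subgroup $M'$ of $H$ and a
cuspidal representation $\Pi'$ of $M'(\mA_E)$. We say that $(M',\Pi')$ \emph{matches}
$\Pi$ if the representations of $H(\mA_E)$ induced from $\Pi'$ and from $\Pi$ have the
same supercuspidal support at $w_1$, and the same Satake parameters at almost all
places of $E$ that are split over $F$. We say that $\Pi$ is \emph{isolated} if every
globally generic matching pair is conjugate to a pair $(M,\Pi')$ such that
$\Pi'_{w_1}\simeq\Pi_{w_1}$ and $\Pi'$ has central character $\omega$. This is a weak
analogue of the classification theorem of Jacquet and Shalika for $\GL_n$.

\begin{theorem}\label{thm2}
Let $H$ and $M\simeq\prod\GL_{n_i}$ be arbitrary. Assume {\rm(U)} and {\rm(R)}, and that
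$\Pi$ is isolated. Then \eqref{main} holds.
\end{theorem}

For example, one may take $L=\U(7)\times\U(1)$, $\U(5)\times\U(3)$ or
$\U(4)\times\U(4)$ for $E_8$, and $L=\U(3)\times\U(1)$ for $F_4$.

\begin{Remark}
The formula \eqref{main} is the sum of the formulas of Conjecture~\ref{conj} over the
parameters lifted from $\Sigma(\sigma)$. Indeed, by {\rm(R)} the restriction to $E$ of
such a parameter has centralizer $Z(\widehat M)$. This is a torus of rank $k$ on which
$\mathrm{Gal}(E/F)$ acts by inversion. Hence $|C_\phi|=2^k$. Moreover
$H^1(\mathrm{Gal}(E/F),Z(\widehat M))=1$, so the parameter is determined by its
restriction to $E$. If the parameter of $\Pi$ has Zariski dense image in $\widehat M$,
Arthur's conjectures predict that $\Pi$ is isolated and that
$\Sigma(\sigma)=\{\sigma\}$. Nothing in this remark is used in the proofs.
\end{Remark}

\begin{Remark}
Our results fall short of Conjecture~\ref{conj} for exceptional groups in several
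respects. They concern only lifts from unitary groups, under {\rm(U)} and {\rm(R)}. We
do not determine the Satake parameters of the lifts at the non-split places, so the
$L$-value in \eqref{main} is that of the lifted parameter. For $F_4$ and $E_8$ we do not
prove that any $\Pi$ is isolated.
\end{Remark}

We now describe the proof. We compare the Kuznetsov formula of $G$ with the relative
trace formula on $H(\mA_E)$ formed from the period over $H(\mA)$ and the Whittaker
period. In type $A$ such comparisons go back to Jacquet and Ye~\cite{JY} and
Flicker~\cite{Fl}. The relation between $G$ and $H$ in general is that of
Prasad~\cite{Pr}. The base change of a lift of $\sigma$ is an Eisenstein series induced
from $\Pi$, and by Shahidi's formula its Whittaker period contains
$L^S(1,\Pi,\hu)^{-1}$. Making the same comparison for $L$ and $M$, we find that the
Whittaker periods on $G$ and on $L$ differ exactly by this factor. Morimoto's theorem
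then gives \eqref{main}.

The comparison needs a fundamental lemma. For $\GL_n$, the lemma of Jacquet and Ye was
proved by Ng\^o~\cite{Ng} in positive characteristic and by Jacquet~\cite{Ja}. We
follow Ng\^o in restating it as the assertion that an involution acts by a sign on
cohomology, and in deforming over a curve. His argument uses iterated Fourier
transforms on spaces of matrices. We replace them by a vanishing theorem in the two top
degrees, which reduces to a computation in the tree of $\mathrm{SL}_2$.

The paper is organized as follows. Section~2 contains notation and a local lemma. We
prove the fundamental lemma in Section~3 and compare the two trace formulas in
Section~4. In Section~5 we prove Theorems~\ref{thm1} and~\ref{thm2}.

\section{Notation}
For an algebraic group $Y$ over $F$ we write $[Y]=Y(F)\backslash Y(\mA)$ and
$[Y_E]=Y(E)\backslash Y(\mA_E)$. Parabolic induction is normalized. At archimedean
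places, test functions are Schwartz functions.

\subsection{Groups}
Fix a pinning $(B=TN,\{x_i\}_{1\le i\le r})$ of $H$, with simple roots $\alpha_i$. It
gives $H$ an integral structure. Let $c_i:N\to\mathbb G_a$ be the $\alpha_i$-coordinate
and put $c=\sum c_i$. Define $i^*$ by $\alpha_{i^*}=-w_0\alpha_i$, and let $n_0$ be the
Tits representative of $w_0$.

Let $\tau$ be the anti-involution of $H$ such that
\[
\tau(x_i(a))=x_{i^*}(a),\qquad \tau(t)=w_0(t)\quad(t\in T).
\]
It satisfies $c\circ\tau=c$. It carries the Tits representative of the $i$-th simple
reflection to that of the $i^*$-th. Hence $\tau(n_0)=n_0$, and $\tau$ fixes $n_0T$
pointwise. We define the group $G$ and the variety $X$ over $F$ by
\[
G(F)=\{g\in H(E):\bar g=\tau(g)^{-1}\},\qquad X(F)=\{x\in H(E):\bar x=x^{-1}\},
\]
and similarly for $F$-algebras. They have the same intersection with $n_0T$, which we
call $\mathcal T$. Let $N_G$ be the maximal unipotent subgroup of $G$ given by $N$. We
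use the characters
\[
\psi_N(n)=\psi(\eta c(n))\ \text{ on }N_G(\mA),\qquad
\psi_E(n)=\psi(\mathrm{Tr}_{E/F}(\eta c(n)))\ \text{ on }N(\mA_E).
\]
At a finite place we put $K_v=G(F_v)\cap H(\cO_{E_v})$. The word spherical refers to
this subgroup. The \emph{basic functions} are the characteristic functions of $K_v$
and of $X(F_v)\cap H(\cO_{E_v})$. The same notation applies to $M$ and $L$.

At a split place, projection to $H(E_w)$ identifies both $G(F_v)$ and $X(F_v)$ with
$H(F_v)$. For $y=(y_1,y_2)\in H(E_w)\times H(E_{\bar w})$, the map
$x\mapsto y^{-1}x\bar y$ on $X(F_v)$ becomes $x\mapsto y_1^{-1}xy_2$. The character
$\psi_E$ becomes $\psi_N\boxtimes\psi_N^{-1}$.

\subsection{Measures}\label{measures}
Choose Haar measures on the $F_v$ so that $\mA/F$ has volume one and $\cO_v$ has volume
one for $v\notin S$. For $v\in S$ we use the gauge forms given by a Chevalley basis on
$H(F_v)$ and its subgroups, and we transport them to $G(F_v)$. For $v\notin S$ the
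groups of integral points have volume one. Since $2\eta$ is a unit outside $S$, the
product formula shows that unipotent groups receive their Tamagawa measures, and that
the measure on $G(\mA)$ is $\Delta_G^S$ times the Tamagawa measure. We use these
measures until Section~5.

\subsection{Local Whittaker periods}
Let $v\in S$, and let $\varrho$ be an irreducible unitary generic representation of
$H(F_v)$. The local Whittaker period $I_v$ is the regularized integral of a matrix
coefficient against $\psi_N^{-1}$; see \cite[Section~2]{LM15} and
\cite[Section~4.3]{Mo}. We put
\[
J_\varrho(\Phi)=\sum_{\varphi}I_v(\varrho(\Phi)\varphi,\varphi),
\]
with $\varphi$ running over an orthonormal basis. For a unitarily induced
representation, $J$ means $J$ of the generic constituent.

Now let $\varrho$ be such a representation of $M(F_v)$. For $y=(y_1,y_2)$ put
\begin{equation}\label{descent}
\Phi_y(m)=\delta_P(m)^{-1/2}\int_{U(F_v)}\Phi(y_1^{-1}umy_2)\,du .
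\end{equation}
Then $y\mapsto\varrho(\Phi_y)$ is the kernel of the operator $(\Ind\varrho)(\Phi)$.
The local Whittaker period of $\Ind\varrho$ is that of $\varrho$ composed with Jacquet
integrals \cite[Proposition~2.8 and Section~2.5]{LM15}. Therefore
\begin{equation}\label{indJ}
J_{\Ind\varrho}(\Phi)=\int_{U'(F_v)^2}J_\varrho(\Phi_{(w_Mu_1,w_Mu_2)})\,
\psi_N(u_1)^{-1}\psi_N(u_2)\,du_1\,du_2 .
\end{equation}
Here $w_M$ is the Tits representative of $w_0^Mw_0$, the group $U'$ is the unipotent
radical of the standard parabolic subgroup conjugate to the opposite of $P$, and the
Jacquet integrals are defined by analytic continuation.

We shall use test functions supported on the big cell $\Omega=Nn_0TN$. The point of the
next lemma is that their level can be fixed in advance.

\begin{lemma}\label{bigcell}
Let $v$ be finite. Let $\varrho_0$ be an irreducible unitary generic subquotient of a
principal series of $H(F_v)$. There is a compact open subgroup $K_1$ with the following
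property. For any finite set of irreducible unitary generic representations
$\varrho\not\simeq\varrho_0$, there is a $K_1$-bi-invariant
$\Phi\in C_c^\infty(\Omega(F_v))$ such that $J_{\varrho_0}(\Phi)\ne0$ and
$J_\varrho(\Phi)=0$ for all $\varrho$ in the set.
\end{lemma}
\begin{proof}
Let $\xi_\varrho$ be the generalized vector such that
$J_\varrho(\Phi)=(\varrho(\Phi)\xi_\varrho,\xi_\varrho)$. Let $N^-$ be opposite to $N$.
Take $\phi_1\in C_c^\infty(N^-B)$ and $\phi_2\in C_c^\infty(\Omega)$, and put
$\Phi^t=\phi_1^**\delta_t*\phi_2$ for $t\in T(F_v)$. All the $\Phi^t$ are bi-invariant
under one subgroup $K_1$.

Suppose that $t$ contracts $N$ strongly enough. For $g_j\in\operatorname{supp}\phi_j$,
the flag $tg_2B$ is then close to $n_0B$, and $g_1^{-1}n_0B$ is opposite to $B$. So
$\Phi^t$ is supported on $\Omega$. Moreover
\[
J_\varrho(\Phi^t)=
(\varrho(t)\varrho(\phi_2)\xi_\varrho,\ \varrho(\phi_1)\xi_\varrho).
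\]
By Casselman's asymptotic formula \cite[Section~4]{Ca}, this is a $T$-finite function
of such $t$. It is given by the non-degenerate pairing of the Jacquet modules along $N$
and $N^-$.

The map $\phi\mapsto\varrho(\phi)\xi_\varrho$ is onto the space of $\varrho$. Its
composite with the projection to the Jacquet module along $N$ is left $N$-invariant and
right $N$-equivariant for a non-degenerate character. No cell $BwN$ other than $\Omega$
supports such a distribution. Hence $C_c^\infty(\Omega)$ already maps onto this
Jacquet module. Likewise $C_c^\infty(N^-B)$ maps onto the Jacquet module along $N^-$.
We may therefore choose $\phi_1$ and $\phi_2$ so that the $T$-finite function attached
to $\varrho_0$ is non-zero.

Distinct generic representations have distinct supercuspidal supports. So the other
$\varrho$ have no exponent in common with $\varrho_0$, and a linear combination of the
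$\Phi^t$ has the required property.
\end{proof}

\section{Fundamental lemma}
In this section $E/F$ is an unramified quadratic extension of non-archimedean local
fields, $\eta$ is a unit, and $\psi$ is unramified. For $x\in\mathcal T(F)$ put
\begin{align*}
O_G(x)&=\int_{N_G(F)^2}1_{H(\cO_E)}(n_1xn_2)\,\psi_N(n_1n_2)\,dn_1\,dn_2,\\
O_X(x)&=\int_{N(E)}1_{H(\cO_E)}(n^{-1}x\bar n)\,\psi_E(n)^{-1}\,dn .
\end{align*}

\begin{theorem}\label{FL}
There is $p_0\ge2$, depending only on the root datum of $H$, such that
\[
O_X(n_0t)=(-1)^{\ord\lambda_0(t)}\,O_G(n_0t)
\]
for all $n_0t\in\mathcal T(F)$, whenever the residue characteristic exceeds $p_0$.
\end{theorem}

\subsection{Geometric reformulation}
Let $\bk$ be the algebraic closure of a finite field of odd characteristic. Put
$\cO=\bk[[z]]$ and $\cK=\bk((z))$. For $t\in T(\cK)$ consider the variety
\[
Y_t=\{(n_1,n_2)\in N(\cO)\backslash N(\cK)\times N(\cK)/N(\cO):
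n_1n_0tn_2\in H(\cO)\}.
\]
It carries the involution $\tau(n_1,n_2)=(\tau(n_2),\tau(n_1))$. Define functions with
values in $\cK/\cO$ by $u_i=c_i(n_2)$ and $v_i=c_{i^*}(n_1)$. They are exchanged by
$\tau$. Thus for $m\in(\cO^\times)^r$ the function
\[
h_m=\sum_i\res\,m_i(u_i+v_i)\,dz
\]
is $\tau$-invariant. Let $\cL(h_m)$ be the pull-back of an Artin--Schreier sheaf by
$h_m$.

\begin{proposition}\label{sign}
The involution $\tau$ acts on $H_c^*(Y_t,\cL(h_m))$ by $(-1)^{\ord\lambda_0(t)}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{FL}, given Proposition~\ref{sign}]
Let $F=\mathbb F_q((z))$ with $q$ odd, and write $g\mapsto g^{(q)}$ for the Frobenius
on coefficients. The maps $g\mapsto\tau(g^{(q)})^{-1}$ and $g\mapsto(g^{(q)})^{-1}$
both fix $n_0t$. They induce two $\mathbb F_q$-structures on $Y_t$, whose Frobenius
morphisms differ by $\tau$. Write $\psi(a)=\psi_0(\res\,ea\,dz)$ with a unit $e$, and
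take $m_i=e\eta$ for all $i$. Then $h_m$ is defined over $\mathbb F_q$ for both
structures. By Lang's theorem, the sums of $\psi_0\circ h_m$ over the rational points
are $O_G(n_0t)$ and $O_X(n_0t)$ respectively. The Lefschetz trace formula gives the
identity.

Both sides are exponential motivic integrals, with parameters $\eta^2$, $t$ and a
scalar describing $\psi$. The transfer principle of Cluckers and
Loeser~\cite[Section~9]{CL} states that, for large residue characteristic, the validity
of an identity between such integrals depends only on the residue field. This gives the
result in characteristic zero.
\end{proof}

The rest of this section proves Proposition~\ref{sign}. Suppose that $Y_t$ is
non-empty. Evaluating characters of $H$ and extreme matrix coefficients of fundamental
representations, we see that the valuation of $t$ is $\alpha=\sum a_i\alpha_i^\vee$ with
integers $a_i\geq0$. Put $d=\sum a_i=\ord\lambda_0(t)$.

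For $s\in T(\cO)$, the map $g\mapsto\tau(s)gs$ induces a $\tau$-equivariant isomorphism
$Y_t\simeq Y_{ts^2}$ which preserves the family of functions $h_m$. Every element of
$T(\cO)$ is a square. Hence we may assume that $t=z^\alpha$ and that $H$ is semisimple.
We write $Y_\alpha$ for $Y_{z^\alpha}$.

Let $o$ be the base point of the affine Grassmannian $\mathrm{Gr}$ of $H$. The map
$(n_1,n_2)\mapsto n_2o$ identifies
\[
Y_\alpha=N(\cK)o\cap z^{-\alpha}N^-(\cK)o .
\]
In particular $T_{\rm ad}(\cO)=(\cO^\times)^r$ acts on $Y_\alpha$. An element $(s_i)$
multiplies $u_i$ by $s_i$ and $v_i$ by $s_i^{-1}$.

\subsection{Vanishing in the two top degrees}
Put $u=(u_i)$ and $v=(v_i)$.

\begin{lemma}\label{dims}
\begin{enumerate}
\item We have $\dim Y_\alpha\le d$.
\item If $d\ge1$, the loci $u=0$ and $v=0$ have dimension at most $d-1$.
\item If $d\geq2$, every fiber of $(u,v)$ on which $u\ne0$ and $v\ne0$ has dimension at
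most $d-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h^+=\sum\res\,u_i\,dz$, and give $Y_\alpha$ its split $\mathbb F_q$-structure. The
Gindikin--Karpelevich formula and the Casselman--Shalika formula \cite{CS} read
\begin{align*}
\sum_\alpha q^{-d}\,|Y_\alpha(\mathbb F_q)|\,e^\alpha
&=\prod_{\beta>0}\frac{1-q^{-1}e^{\beta^\vee}}{1-e^{\beta^\vee}},\\
\sum_\alpha q^{-d}\sum_{y\in Y_\alpha(\mathbb F_q)}\psi_0(h^+(y))\,e^\alpha
&=\prod_{\beta>0}(1-q^{-1}e^{\beta^\vee}).
\end{align*}
The first formula gives (1). Let $N_j$ be the number of rational points with $h^+=j$.
Since $h^+$ has weight one for an action of $\mathbb G_m$, the two formulas give
$N_0+(q-1)N_1=O(q^d)$ and, when $d\ge1$, $N_0-N_1=O(q^{d-1})$. Thus $N_0=O(q^{d-1})$.
This proves (2) for $u$, and applying $\tau$ proves it for $v$.

We turn to (3). The dimension of the $T_{\rm ad}(\cO)$-orbit of a value $(u,v)$ is the
sum over $i$ of the larger of the pole orders of $u_i$ and $v_i$. If it is at least
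two, (3) follows from (1). Otherwise there is an $i$ such that $u_j=v_j=0$ for $j\ne i$,
and $u_i=a/z$, $v_i=b/z$ with $a,b\in\bk^\times$.

We use the reduction to rank one of Braverman and Gaitsgory~\cite{BG}. Let $M_i$ be the
Levi subgroup with roots $\pm\alpha_i$, and let $x_{-i}$ parametrize its negative root
group. Let $r^\pm:\mathrm{Gr}\to\mathrm{Gr}_{M_i}$ be the retractions along the
standard parabolic subgroup with Levi $M_i$ and along its opposite. They are
$M_i(\cK)$-equivariant. Our fiber lies in
\[
Y(a,b)=\{y\in Y_\alpha:u_i=a/z,\ v_i=b/z\}
=\{y\in\mathrm{Gr}:r^+(y)=p_a,\ r^-(y)=p'_b\},
\]
where $p_a=x_i(a/z)o$ and $p'_b=z^{-\alpha}x_{-i}(\pm b/z)o$, with a fixed sign.

Each connected component of $\mathrm{Gr}_{M_i}$ is identified with the set of vertices
of one parity in the tree of $\mathrm{SL}_2(\cK)$. Number the standard apartment so
that $o$ is the vertex $0$ and $z^{-\alpha}o$ is the vertex
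$n=\langle\alpha_i,\alpha\rangle$. Then $p_a$ is a neighbor of the vertex $1$, and
$p'_b$ is a neighbor of the vertex $n-1$. Neither lies on the apartment. Hence their
distance is $|n-2|+2$, unless $n=2$ and they are the same vertex.

The pairs $(a,b)$ of the first kind form an open subset of $\mathbb G_m^2$, and the
corresponding pairs $(p_a,p_b')$ are conjugate under $\mathrm{SL}_2(\cK)$. So these
$Y(a,b)$ all have the same dimension, which is at most $d-2$ by (1).

In the remaining case let $y$ lie in our fiber, and put $y'=x_i(-a/z)y$. Then
$r^+(y')=o$ and $r^-(y')=z^{-\alpha+\alpha_i^\vee}o$, while $u_j(y')=u_j(y)=0$ for
$j\neq i$. So the fiber embeds in the locus $u=0$ of $Y_{\alpha-\alpha_i^\vee}$. By (2)
this locus has dimension at most $d-2$.
\end{proof}

\begin{lemma}\label{van}
If $d\ge1$, then $H_c^{2d}(Y_\alpha,\cL(h_m))=0$ for every $m$. If $d\geq2$, then
$H_c^{2d-1}(Y_\alpha,\cL(h_m))=0$ for $m$ in a dense open set.
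\end{lemma}
\begin{proof}
Choose $D$ so that $(u,v)$ takes values in the vector space $V=(z^{-D}\cO/\cO)^{2r}$.
Only the class of $m$ modulo $z^D$ matters.

Let $C$ be a component of $Y_\alpha$ of dimension $d$. It is stable under
$T_{\rm ad}(\cO)$, and $u$ does not vanish identically on it. Hence
$\sum\res\,m_iu_i\,dz$ does not vanish identically on $C$. On a general orbit of the
diagonal $\mathbb G_m\subset T_{\rm ad}$ in $C$, the function $h_m$ is therefore
$s\mapsto as+bs^{-1}$ with $a\ne0$. So $\cL(h_m)$ is non-constant on every dense open
subset of $C$. This proves the first assertion.

Let $Y^\circ$ be the open set where $u\ne0$ and $v\neq0$. By Lemma~\ref{dims}(2), its
complement has no cohomology in degree $2d-1$. By Lemma~\ref{dims}(1) and (3), the
direct image with compact support of the constant sheaf under $(u,v):Y^\circ\to V$ lies
in perverse degrees at most $2d-2$ \cite[4.2.4]{BBD}. The Fourier transform is exact
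for the perverse $t$-structure \cite{Lau}. It follows that for general $(m,m')$ the
sheaf attached to $\sum\res\,(m_iu_i+m_i'v_i)\,dz$ has no $H_c^{2d-1}$ on $Y^\circ$,
and hence none on $Y_\alpha$. This property of $(m,m')$ is invariant under
$T_{\rm ad}(\cO)$. Every orbit of pairs of units contains a pair with $m=m'$, so the
second assertion follows.
\end{proof}

\subsection{Proof of Proposition~\ref{sign}}
We use induction on $d$. If $d=0$, then $Y_\alpha$ is a point. If
$\alpha=\alpha_i^\vee$, a computation in $\mathrm{SL}_2$ gives
$Y_\alpha=\{(a,b):ab=\pm1\}$, where $u_i=a/z$, $v_i=b/z$ and the sign is fixed. The
involution exchanges $a$ and $b$, and $h_m=m_i(0)(a+b)$ identifies $Y_\alpha/\tau$ with
the affine line. The $\tau$-invariant part of the cohomology is thus the cohomology of
the Artin--Schreier sheaf on the line, which is zero. So $\tau=-1$.

Let $d\ge2$. For a tuple $Q=(Q_i)$ of monic polynomials of degrees $a_i$, put
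$t_Q=\prod\alpha_i^\vee(Q_i)$. Let $N^1$ be the kernel of $N[[z^{-1}]]\to N$, and put
\[
Z=\{(n_1,Q,n_2):n_1,n_2\in N^1,\ n_1n_0t_Qn_2\in H[z]\}.
\]
This is the open Zastava space; see \cite{FM} and \cite[Section~2]{BFN}. We need three
of its properties.

First, $Z$ is affine, being closed in an affine scheme.

Second, $Z$ is smooth of dimension $2d$. Indeed, sending $g=n_1n_0t_Qn_2$ to
$z\mapsto g(z)B$ identifies $Z$ with the space of maps $f:\mathbb P^1\to H/B$ of degree
$\alpha$ with $f(\infty)=n_0B$. For the inverse, lift $f$ over the affine line to $H$,
so that the $Q_i$ are monic. The lift is unique up to $N[z]$, and this ambiguity is
removed by requiring $n_2\in N^1$. The space of such maps is smooth of dimension $2d$,
because the tangent bundle of $H/B$ is globally generated.

Third, taking polar parts identifies the fiber of $Z$ over $Q$ with the product of the
varieties $Y_{t_Q}$ formed at the zeros of $\prod Q_i$. This identification commutes
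with $\tau$.

Take $D$ large. Let $\mathcal B$ be the smooth variety of pairs $(Q,m)$, where the
$m_i$ are polynomials of degree less than $D$ prime to $\prod Q_j$. Let
$f:\mathcal Z\to\mathcal B$ be the base change of $Z$. Let $h$ be the function on
$\mathcal Z$ given by the coefficient of $z^{-1}$ in
$\sum m_i\,(c_i(n_2)+c_{i^*}(n_1))$. On each fiber, $h$ is the sum of the local
functions $h_m$. Since $f$ is affine and $\mathcal Z$ is smooth of dimension
$\dim\mathcal B+d$, the complex
\[
\mathcal F=Rf_!\,\cL(h)[\dim\mathcal B+d]
\]
lies in non-negative perverse degrees \cite[4.1.2]{BBD}. So does its direct summand
$\mathcal F'$ on which $\tau$ acts by $-(-1)^d$. We must show that $\mathcal F'=0$.

By the K\"unneth formula and the induction hypothesis, $\mathcal F'$ is supported on the
locus $\mathcal B_0$ where $\prod Q_i$ has only one zero. This locus is irreducible of
codimension $d-1$. Suppose that $\mathcal F'\neq0$, and let $e$ be the codimension in
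$\mathcal B$ of a component of its support. By the bound on perverse degrees, the fiber
over a general point of this component has non-zero $H_c^j$ for some $j\ge d+e$. After
a translation of $z$, this fiber is $(Y_\alpha,h_m)$. If $e\ge d$, this contradicts
Lemma~\ref{dims}(1) or the first part of Lemma~\ref{van}. If $e=d-1$, the component is
$\mathcal B_0$, so $m$ is general, and the second part of Lemma~\ref{van} excludes the
remaining degree $j=2d-1$. \qed

\section{Relative trace formula and Whittaker periods}
We return to the global setting. In this section the case $M=H$ is allowed.

\subsection{Geometric comparison}
For a test function $f$ on $G(\mA)$, with automorphic kernel $K_f$, put
\[
\mathcal J(f)=\int_{[N_G]^2}K_f(n_1,n_2)\,\psi_N(n_1)^{-1}\psi_N(n_2)\,dn_1\,dn_2 .
\]
For a test function $\Phi$ on $X(\mA)$ put
\[
\Theta_\Phi(y)=\sum_{x\in X(F)}\Phi(y^{-1}x\bar y),\qquad
\mathcal I(\Phi)=\int_{[N_E]}\Theta_\Phi(n)\,\psi_E(n)^{-1}\,dn .
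\]
The function $\Theta_\Phi$ has uniform moderate growth on $[H_E]$. It is invariant under
the center of $H(\mA)$. We say that $f$ and $\Phi$ \emph{correspond} if both are basic
at the non-split places, and if on the product of the split places
$\Phi=f\cdot\prod_v(\Upsilon_w\circ\nu_H)^{-1}$.

\begin{proposition}\label{geom}
Suppose that $f$ and $\Phi$ correspond, and that at $v_0$ they are supported on
$\Omega(F_{v_0})$. Then $\mathcal J(f)=\mathcal I(\Phi)$.
\end{proposition}
\begin{proof}
Only rational points of the big cell contribute. On both sides the orbits of such points
are represented by $\mathcal T(F)$ and have trivial stabilizers. Let
$x=n_0t\in\mathcal T(F)$. At a split place the two orbital integrals differ by the
factor $\Upsilon_w(\nu_H(x))^{-1}$. At a non-split place they differ by the sign in
Theorem~\ref{FL}. Put $a=\lambda_0(t)$. It suffices to show that
\begin{equation}\label{signs}
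\prod_{v\text{ non-split}}(-1)^{\ord_va}=\prod_{v\text{ split}}\Upsilon_w(\nu_H(x))^{-1}.
\end{equation}
The left side is $\prod_{v\text{ non-split}}\Upsilon_v(a)$, which equals
$\prod_{v\text{ split}}\Upsilon_w(a/\bar a)^{-1}$. From $\bar x=x^{-1}$ we get
$\bar t=w_0(t)^{-1}n_0^{-2}$, so $a/\bar a=\pm\nu_H(x)$. Finally
$\prod_{v\text{ split}}\Upsilon_w(-1)=\Upsilon(\eta)=1$ by (U). This proves
\eqref{signs}.
\end{proof}

\subsection{Contribution of Eisenstein series}
A function of uniform moderate growth is the absolutely convergent sum of its components
along the cuspidal data $\chi$ \cite[Theorem~2.9.4.1]{BCZ}. Thus
$\Theta_\Phi=\sum_\chi\Theta_{\Phi,\chi}$ and $\mathcal I=\sum_\chi\mathcal I_\chi$. If
$\chi$ is not globally generic, its pseudo-Eisenstein series have no Whittaker
coefficient, and $\mathcal I_\chi=0$. A superscript $M$ indicates the corresponding
objects for $M$.

Let $\mathcal P$ be the set of cuspidal representations $\Pi'$ of $M(\mA_E)$ which are
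unramified outside $S$, have central character $\omega$, and satisfy
$\Pi'_{w_1}\simeq\Pi_{w_1}$. By (R), distinct members of $\mathcal P$ define distinct
cuspidal data of $H$. We index the components by $\Pi'$ itself. Note that $\omega$ is
trivial on $A(\mA)$, because $\nu_M=2\lambda_0$ on $A$.

Let $\Pi'\in\mathcal P$. As $\Theta^M_\Phi$ is invariant under $A(\mA)$, the map
$\Phi\mapsto\Theta^M_{\Phi,\Pi'}$ is an equivariant map to $\Pi'$. It is zero unless
$\Pi'_{\bar w}$ is the contragredient of $\Pi'_w$ at every split place. In that case it
factors at each split place through $\Phi_v\mapsto\Pi'_w(\Phi_v)$. By the uniqueness of
Whittaker functionals, there is a constant $b(\Pi')$ such that
\begin{equation}\label{defb}
\mathcal I^M_{\Pi'}(\Phi)=b(\Pi')\prod_{v\in S}J_{\Pi'_w}(\Phi_v)
\end{equation}
whenever $\Phi=\otimes\Phi_v$ is basic outside $S$.

\begin{proposition}\label{eis}
Let $\Pi'\in\mathcal P$, and let $\Phi=\otimes\Phi_v$ on $X(\mA)$ be basic outside $S$.
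Then
\[
\mathcal I_{\Pi'}(\Phi)=\frac{b(\Pi')}{L^S(1,\Pi',\hu)}
\prod_{v\in S}J_{\Ind\Pi'_w}(\Phi_v).
\]
\end{proposition}
\begin{proof}
By continuity we may assume that $\Phi$ is finite under a maximal compact subgroup. We
first show that only the closed orbit contributes to the constant terms. For the
general form of such computations, see Lapid and Rogawski~\cite{LR}.

Let $P_1=MU_1$ be any parabolic subgroup with Levi $M$. Let $\Lambda(\Phi)$ be the
pairing on $[M_E]$ of the constant term of $\Theta_\Phi$ along $P_1$ with a form in
$\Pi'$, cut off by a compactly supported function on $M(\mA_E)^1\backslash M(\mA_E)$.
As a function of $\Phi_{v_1}\in C_c^\infty(H(F_{v_1}))$, it factors through the Jacquet
module along $U_1\times U_1$. More precisely, it factors through the direct summand
which is supercuspidal for the first copy of $M$, and on which
$A(\cO_{v_1})^2$ acts by $\omega_{w_1}\boxtimes\omega_{w_1}^{-1}$.

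By the geometric lemma \cite{BZ}, a double coset $P_1sP_1$ contributes to this summand
only if $s$ can be chosen to normalize $M$ and to fix $\omega_{w_1}$ on
$A(\cO_{v_1})$. By (R), this forces $P_1sP_1=P_1$. Hence $\Lambda(\Phi)$ is unchanged
when we cut off $\Phi_{v_1}$ to an open and closed neighborhood of $P_1(F_{v_1})$.
Shrinking the neighborhood and using dominated convergence, we see that only the terms
$x\in X(F)\cap P_1(E)$ contribute to $\Lambda(\Phi)$. The same applies to all
translates of $\Phi$.

By Hilbert's Theorem 90, these terms are $x=p^{-1}\bar p$ with
$p\in P_1(F)\backslash P_1(E)$. Their contribution to the constant term at $my$ is
$\delta_{P_1}(m)^{1/2}\,\Theta^M_{\Phi_y}(m)$, where
\[
\Phi_y(m^{-1}\bar m)=\delta_{P_1}(m)^{-1/2}
\int_{U_1(\mA)\backslash U_1(\mA_E)}\Phi\bigl((umy)^{-1}\overline{umy}\bigr)\,du .
\]
Here $\delta_{P_1}$ is the modulus character of $P_1(\mA_E)$. At a split place this is
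the function \eqref{descent}. At $v\notin S$ with $y_v=1$, it is the basic function.

Therefore the cuspidal component of $\Theta_{\Phi,\Pi'}$ along $P_1$ and the unramified
twists of $\Pi'$ is the element
\[
\varphi_{P_1}:y\longmapsto\Theta^M_{\Phi_y,\Pi'}
\]
of $\Ind_{P_1}\Pi'$. Up to conjugation these are all its cuspidal components, and they
determine it \cite[I.3.4]{MW}. In particular $\Theta_{\Phi,\Pi'}$ has an infinitesimal
character. So it is an automorphic form with cuspidal support $(M,\Pi')$.

By Franke's theorem (\cite{Fr}, \cite[Theorem~1.4]{FS}), such a form is a sum of
Laurent coefficients of Eisenstein series at this cuspidal support. Eisenstein series
and intertwining operators are holomorphic on the unitary axis. Using the functional
equations, we can thus write $\Theta_{\Phi,\Pi'}$ as a sum of derivatives at $\lambda=0$
of series $E(\varphi,\lambda)$ with $\varphi\in\Ind_P\Pi'$. By (R), the cuspidal
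component of $E(\varphi,\lambda)$ along $P$ and the twists of $\Pi'$ is just
$\varphi_\lambda$. Comparing these components, we obtain
\[
\Theta_{\Phi,\Pi'}=E(\varphi_P,0).
\]

By Shahidi's formula \cite{Sh}, the Whittaker period of $E(\varphi_P,0)$ is
$L^S(1,\Pi',\hu)^{-1}$ times the Jacquet integral, over the places above $S$, of
$y\mapsto\mathcal I^M_{\Pi'}(\Phi_y)$. Now apply \eqref{defb} and \eqref{indJ}.
\end{proof}

\subsection{Spectral comparison}
A \emph{type} is a family $\bt=(\bt_v)$ of irreducible unitary representations of the
groups $H(F_v)$, indexed by the split places, which are generic for $v\in S$ and
spherical for $v\notin S$. A representation $\pi$ of $G(\mA)$ has type $\bt$ if it is
spherical outside $S$ and $\pi_v\otimes(\Upsilon_w\circ\nu_H)\simeq\bt_v$ for all split
$v$. We define $a_G(\bt)$ by
\[
\sum_{\pi}\sum_{\varphi}W(\pi(f)\varphi)\overline{W(\varphi)}
=a_G(\bt)\prod_{v\in S}J_{\bt_v}(\Phi_v).
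\]
Here $f$ and $\Phi$ correspond and are basic outside $S$, the sum is over the cuspidal
$\pi$ of type $\bt$, and $\varphi$ runs over an orthonormal basis of $\pi$. The sum over
$\pi$ is finite by Harish-Chandra's finiteness theorem.

For $\Pi'\in\mathcal P$, let $\bt(\Pi')$ be the type formed by the generic or spherical
constituents of the $\Ind\Pi'_w$. The lifts of $\sigma$ are the cuspidal
representations of type $\bt(\Pi)$.

\begin{proposition}\label{spec}
Suppose that $\Pi$ is isolated, and put $\bt=\bt(\Pi)$. Then
\[
a_G(\bt)=\sum_{\Pi'\in\mathcal P,\ \bt(\Pi')=\bt}\frac{b(\Pi')}{L^S(1,\Pi',\hu)} .
\]
\end{proposition}

The sum is finite, since the type bounds the level and leaves finitely many
infinitesimal characters for $\Pi'$. The proof does not use $\sigma$. It applies to any
isolated member $\Pi$ of $\mathcal P$ such that $\Pi_{\bar w}\simeq\Pi_w^\vee$ at all
split places and $\Pi_{w}$ is a subquotient of a principal series for $w$ above $v_0$.

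\begin{proof}
Take $K_1$ from Lemma~\ref{bigcell} for $\varrho_0=\bt_{v_0}$. Let $\mathcal G$ be the
restricted product of the $H(F_v)$ over the split places $v\ne v_0$. Let $\bt'$ be the
irreducible representation of $\mathcal G$ given by $\bt$. For a test function $\Phi'$
on $\mathcal G$ which is spherical outside $S$, let $J_{\bt'}(\Phi')$ be the product of
the $J_{\bt_v}$ for $v\in S\setminus\{v_0\}$ and the Hecke eigenvalues of the $\bt_v$
for $v\notin S$. We consider functions $\Phi=\Phi'\otimes\Phi_0$, basic at the
non-split places, where $\Phi_0$ at $v_0$ is $K_1$-bi-invariant and supported on the big
cell.

\emph{Step 1.} We claim that there is $\Phi'$ with $J_{\bt'}(\Phi')\ne0$ and the
following property. For all $\Phi_0$ we have $\Theta_{\Phi,\chi}=0$ for every $\chi$
attached to a proper Levi subgroup, except for finitely many $\chi$, each containing a
pair that matches $\Pi$.

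Start from any $\Phi'$ with $J_{\bt'}(\Phi')\ne0$, written as a convolution by a test
function on $H(\mA_E)$. We use the multipliers of Beuzart-Plessis, Liu, Zhang and
Zhu~\cite[Theorem~2.13 and Section~3]{BLZZ}. They construct an algebra of
Weyl-invariant entire functions of the infinitesimal character which act on the
Schwartz space. It is stable under multiplication by invariant entire functions of
moderate growth in vertical strips. For a given level, it contains a function which
takes the value $1$ at the infinitesimal character $\xi_0$ of $\Ind\Pi$ and kills all
but finitely many $\chi$ attached to proper Levi subgroups.

We remove each remaining $\chi$ that contains no matching pair by their argument, with
the Bernstein center at $w_1$ added to the Hecke operators. Let $\mathcal A$ be the
tensor product of this Bernstein center and the spherical Hecke algebras at the places
of $E$ above the split places outside $S$. Let $(M',\Pi')\in\chi$. The infinitesimal
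characters of the twists $\Pi'_\lambda$ form an affine subspace $\xi'+\lambda$. Let
$\xi\mapsto\lambda(\xi)$ be the orthogonal projection to this subspace. Consider the
polynomials in $\xi$ vanishing on the subspace, and the elements
$a-a(\Ind\Pi'_{\lambda(\xi)})$ with $a\in\mathcal A$. They all vanish on the family
$\Pi'_\lambda$. Since no $\Pi'_\lambda$ matches $\Pi$, a general finite linear
combination of them is non-zero when $\mathcal A$ is evaluated at $\Ind\Pi$ and $\xi$ is
any Weyl translate of $\xi_0$. The product of its Weyl translates kills $\chi$ and is
non-zero at $\Ind\Pi$. Applying all these multipliers changes $J_{\bt'}(\Phi')$ by a
non-zero scalar, and the claim follows.

\emph{Step 2.} For $g\in\mathcal G$, replace $\Phi'$ by
$\phi_1*\delta_g*\Phi'*\phi_2$. Here $\phi_1$ and $\phi_2$ are basic outside $S$, and
are chosen so that $J_{\bt'}$ remains non-zero at $g=1$. This preserves the vanishing
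in Step~1. We regard both sides of Proposition~\ref{geom} as functions of $g$.

The function $\mathcal J$ is a matrix coefficient of $L^2([G])$, twisted by
$\Upsilon\circ\nu_H$, formed from two Poincar\'e series. The sum of the
$\mathcal I_\chi$ over the data with Levi subgroup $H$ is likewise a matrix coefficient
of the space of cusp forms on $[H_E]$ modulo the center of $H(\mA)$. Since $\Pi$ is
isolated, the other non-zero terms are finitely many $\mathcal I_{\Pi'}$ with
$\Pi'\in\mathcal P$. By Proposition~\ref{eis}, each is a matrix coefficient of the
irreducible representation of $\mathcal G$ given by $\bt(\Pi')$.

In a unitary representation of $\mathcal G$, the projection to the $\bt'$-isotypic part
lies in the von Neumann algebra generated by $\mathcal G$. So an identity between matrix
coefficients remains true when we keep only their $\bt'$-isotypic parts. At our level,
Harish-Chandra's theorem shows that these parts involve only finitely many discrete
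automorphic representations.

Those on $G$ are cuspidal. Indeed, their components at $v_1$ have unitary supercuspidal
support, whereas a non-cuspidal discrete representation has a constant term with a
non-unitary exponent \cite[I.4.11]{MW}. A cusp form on $[H_E]$ which contributes is
globally generic and matches $\Pi$. So there is none if $M\ne H$. If $M=H$, it belongs
to $\mathcal P$ and its contribution is given by \eqref{defb}.

\emph{Step 3.} Put $g=1$ and divide by $J_{\bt'}$. We obtain
\[
\sum_{\varrho}a_G(\bt'\otimes\varrho)\,J_\varrho(\Phi_0)
=\sum_{\Pi'}\frac{b(\Pi')}{L^S(1,\Pi',\hu)}\,J_{\bt(\Pi')_{v_0}}(\Phi_0),
\]
where $\bt(\Pi')$ agrees with $\bt$ away from $v_0$. Both sums run over finite sets
which do not depend on $\Phi_0$. By Lemma~\ref{bigcell}, we may choose $\Phi_0$ so that
only $J_{\bt_{v_0}}$ is non-zero. This proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{thm1} and Theorem~\ref{thm2}}

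\subsection{Proof of Theorem~\ref{thm2}}
By the normalization in Section~\ref{measures}, the left side of \eqref{main} equals
\begin{equation}\label{lhs}
\Delta_G^S\,a_G(\bt(\Pi))\prod_{v\in S}
\frac{I_v(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.
\end{equation}
In view of Proposition~\ref{spec}, it remains to compute $b(\Pi')$ for
$\Pi'\in\mathcal P$ with $\bt(\Pi')=\bt(\Pi)$. We claim that
\begin{equation}\label{valueb}
b(\Pi')=\sum_{\sigma'}\frac{2^{-k}}{L^S(1,\sigma',\Ad)},
\end{equation}
where $\sigma'$ runs over the classes of generic cuspidal representations of $L(\mA)$
which are spherical outside $S$ and satisfy
$\mathrm{BC}(\sigma')\otimes(\Upsilon\circ\nu_M)\simeq\Pi'$.

Both sides vanish unless $\Pi'_{\bar w}\simeq(\Pi'_w)^\vee$ at all split places, so we
assume this. Regard $M$ as a Levi subgroup of itself. Then $\Pi'$ is isolated, because
$\Pi'_{w_1}$ is supercuspidal and a Hecke character of $E$ is determined by its split
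components. By Ramakrishnan~\cite{Ra}, a cuspidal representation of $\GL_n(\mA_E)$ is
determined by almost all of its split components. So Proposition~\ref{spec} for $M$ has
a single term, and gives $b(\Pi')=a_L((\Pi'_w)_v)$. By the same theorem, the generic
cuspidal representations of $L(\mA)$ of this type are the $\sigma'$ in \eqref{valueb}.

The base change of each factor of $\sigma'$ is cuspidal. Morimoto's theorem
\cite[Theorems~1.1 and~1.2]{Mo} states that Conjecture~\ref{conj} holds for every
generic cuspidal representation of $\U(n)$, with $|C_\phi|=2$ when the base change is
cuspidal. Applying it to the $k$ factors, and using \eqref{lhs} for $L$, we obtain
\eqref{valueb}.

Finally, the $\sigma'$ that occur as $\Pi'$ varies are exactly the members of
$\Sigma(\sigma)$. One inclusion is clear. Conversely, for $\sigma'\in\Sigma(\sigma)$
the twisted base change $\Pi'$ matches $\Pi$. So it is conjugate to a member of
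$\mathcal P$. The conjugating element fixes $\Pi_{w_1}$, and by (R) it lies in $M$.
Thus $\Pi'\in\mathcal P$. Combining Proposition~\ref{spec}, \eqref{lhs} and
\eqref{valueb} gives \eqref{main}. \qed

\subsection{Proof of Theorem~\ref{thm1}}
We shall show that $\Pi$ is isolated by using Eisenstein series on $H^+$. We first
record what we need from the Langlands--Shahidi method. Below, $L$-functions are
partial $L$-functions over $E$, omitting a finite set of places that contains the
archimedean and the ramified ones.

\begin{lemma}\label{LS}
Let $H_1$ be a maximal Levi subgroup of a split reductive group $H_2$ over $E$. Suppose
that $\widehat H_1$ acts on the dual nilradical by $r_1\oplus r_2$, in the usual grading,
with $\dim r_2\le1$. Let $\Pi'$ be a unitary generic cuspidal representation of a Levi
subgroup $M'\subset H_1$. Then $L(s,\Pi',r_1)$ is meromorphic, and:
\begin{enumerate}
\item It has no zero at $s=1$, provided that $r_2=0$ or that the Hecke character
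$r_2(\Pi')$ is non-trivial.
\item Suppose that no non-trivial element of $W(H_2,M')$ fixes $\Pi'$ up to an
unramified twist. Then it has no pole for real $s\geq1$ and no zero for real $s>1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Lambda(s)=L(1+s,\Pi',r_1)L(1+2s,\Pi',r_2)$. This is a product of the functions
whose inverses appear in the Whittaker coefficients of the Eisenstein series induced
from $\Pi'$ to certain Levi subgroups of $H_2$ in which $M'$ is maximal \cite{Sh}. These
series are holomorphic at $s=0$, which gives (1). Under the assumption of (2), they and
their intertwining operators are holomorphic for $s\ge0$ \cite[IV.3.12]{MW}. So
$\Lambda(s)$ has no zero for $s>0$. A local intertwining operator is nowhere
identically zero, so $L(s,\Pi',r_1)L(2s,\Pi',r_2)/\Lambda(s)$ is also holomorphic for
$s>0$. For $s\ge1$ the factors involving $r_2$ are finite and non-zero. Hence a pole of
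$L(\,\cdot\,,\Pi',r_1)$ at $s\ge1$ would give poles at $s+1,s+2,\dots$, which is
impossible. Meromorphy follows from the same constant terms.
\end{proof}

Apply the lemma to $\GL_5\times\GL_1$ in $\GL_6$ and in $\mathrm{GSpin}_{10}$, where
$r_2=0$ and the relative Weyl group is trivial. We obtain:
\begin{itemize}
\item[($*$)] the standard and exterior square $L$-functions of a unitary cuspidal
representation of $\GL_5(\mA_E)$, twisted by any unitary Hecke character, are finite
and non-zero for real $s\geq1$.
\end{itemize}

Now let $H^+\supset H\supset M$ be as in Theorem~\ref{thm1}. The derived group of $M$
is $\mathrm{SL}_5$. The component group of its center is a quotient both of $\mu_5$ and
of the center of $H^+$, so it is trivial. The center has rank $k=3$ (resp.\ $4$), and
$\GL_k(\mZ)$ acts transitively on the embeddings of $\mu_5$ in $\mathbb G_m^k$. Hence
$M\simeq\GL_5\times\GL_1^{k-1}$. Each constituent of
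$\mathrm{Lie}\,\widehat H^+/\mathrm{Lie}\,\widehat M$ is, up to a twist and duality, a
character, the standard representation or the exterior square of $\GL_5$. The
characters correspond to the roots $\gamma$ orthogonal to $M$, and they give the Hecke
characters $\omega\circ\gamma^\vee$.

Let $\varpi$ be the fundamental weight which is a character of $H$. The representation
$r_1$ for $H\subset H^+$ has dimension $27$ (resp.\ $56$). Twisting by
$\kappa\circ\varpi$, for a Hecke character $\kappa$, twists $r_j$ by $\kappa^j$. We
write $\Pi'\otimes\kappa$ for this twist. Let $\Gamma$ be the set of roots $\gamma$ of
$H^+$ which are orthogonal to $M$ and satisfy $\langle\varpi,\gamma^\vee\rangle=1$. We
claim that
\begin{equation}\label{lattice}
X_*(A)\text{ is generated by the }\gamma^\vee\ (\gamma\in\Gamma)
\text{ and the cocharacters of the center of }H .
\end{equation}
In $E_8$, the roots orthogonal to $M$ form a system of type $A_4$ which contains
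$\varpi$. The set $\Gamma$ has six elements and generates its root lattice, of
discriminant $5$. In $E_7$, they form a system of type $A_2$. The set $\Gamma$ consists
of two roots with inner product $1$, and together with $2\varpi$, of norm $6$, they
generate a lattice of discriminant $10$. In both cases the lattice has rank $k$ and
square-free discriminant. This proves \eqref{lattice}.

\begin{Definition}\label{gp}
For $\gamma\in\Gamma$ put $\kappa_\gamma=(\omega\circ\gamma^\vee)^{-1}$. We say that
$\omega_{w_1}$ is in \emph{general position} if, for each $\gamma\in\Gamma$, the
restriction of $\omega\cdot(\kappa_\gamma\circ\varpi)$ to $A(\cO_{w_1})$ has stabilizer
$\{1,s_\gamma\}$ in $W(H^+,M)$, where $s_\gamma$ is the reflection in $\gamma$.
\end{Definition}

\begin{Remark}\label{twist}
General position implies the condition on $\omega_{w_1}$ in {\rm(R)}. An element of
$W(H^+,M)$ other than $1$ and $s_\gamma$ does not fix the hyperplane orthogonal to
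$\gamma^\vee$ pointwise. So the characters of $A(\cO_{w_1})$ which are not in general
position lie in finitely many subgroups of infinite index. Twisting $\sigma$ by
automorphic characters trivial at the non-split places moves this character through a
coset of a subgroup of finite index. Such a coset is not covered by finitely many
subgroups of infinite index. Hence infinitely many twists are in general position.
\end{Remark}

\begin{proposition}\label{isolated}
Under the assumptions of Theorem~\ref{thm1}, $\Pi$ is isolated.
\end{proposition}
\begin{proof}
Let $(M',\Pi')$ be a generic matching pair. After a conjugation, $M'\supset M$ and
$\Pi'_{w_1}$ has supercuspidal support $(M,\Pi_{w_1})$ in $M'$. In particular $\Pi'$ is
unitary. Fix $\gamma\in\Gamma$ and put $\kappa=\kappa_\gamma$. We first show that
\begin{equation}\label{pole}
L(s,\Pi'\otimes\kappa,r_1)\text{ has a pole at }s=1 .
\end{equation}
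The function $L(s,\Pi\otimes\kappa,r_1)$ has the zeta function of $E$ as a factor. By
($*$) its other factors do not vanish at $1$, so it has a pole there. If enough places
are omitted, the quotient
\[
R(s)=L(s,\Pi'\otimes\kappa,r_1)/L(s,\Pi\otimes\kappa,r_1)
\]
is an Euler product over non-split places.

Choose a unitary Hecke character $\kappa_1$ of $E$ which is trivial at the non-split
places and highly ramified at $w_1$, and omit its ramified places as well. One may take
the base change of a character of $\U(1)$. Replacing $\kappa$ by $\kappa\kappa_1$ does
not change $R(s)$. After this replacement, the numerator has no zero at $1$ by
Lemma~\ref{LS}(1). The denominator has no pole at $1$, by ($*$) and because its Hecke
characters are now ramified. So $R(s)$ has no zero at $1$, and \eqref{pole} follows.

By Lemma~\ref{LS}(2), some $n\in N_{H^+}(M')\setminus M'$ fixes $\Pi'\otimes\kappa$ up
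to an unramified twist. It therefore fixes the inertial class of the supercuspidal
support at $w_1$. Modifying $n$ by an element of $M'$, we may assume that it normalizes
$M$ and fixes $\omega\cdot(\kappa\circ\varpi)$ on $A(\cO_{w_1})$. By general position,
$n\in s_\gamma M$. Thus $s_\gamma$ preserves the root system of $M'$. As $\gamma$ is not
in the span of this root system, it is orthogonal to it. This holds for every
$\gamma\in\Gamma$, so $M'=M$ by \eqref{lattice}.

Let $\omega'$ be the central character of $\Pi'$. By \eqref{pole} and ($*$), we have
$\omega'\circ\gamma_1^\vee=\omega\circ\gamma^\vee$ for some $\gamma_1\in\Gamma$. Since
$\omega'_{w_1}=\omega_{w_1}$, the reflection $s_{\gamma_1}$ lies in the stabilizer of
Definition~\ref{gp}. Hence $\gamma_1=\gamma$. Also $\omega'=\omega$ on the center of
$H$, because this holds at almost all split places. By \eqref{lattice}, we conclude
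that $\omega'=\omega$.
\end{proof}

By Proposition~\ref{isolated} and Theorem~\ref{thm2}, the formula \eqref{main} holds.
It remains to show that a globally generic lift exists. Let $\sigma'\in\Sigma(\sigma)$,
with twisted base change $\Pi'$. Each factor of $L^S(s,\Pi',\hu)$ is either as in
($*$), or is the $L$-function of $\omega\circ\gamma^\vee$ for a root $\gamma$ of $H$
orthogonal to $M$. Such a character is ramified at $w_1$ by (R). So $L^S(s,\Pi',\hu)$
is finite and non-zero for real $s\geq1$. It is real there, since $\Pi'$ is unitary and
conjugate self-dual, and it tends to $1$ as $s\to\infty$. Hence $L^S(1,\Pi',\hu)>0$.
Morimoto's formula shows that $L^S(1,\sigma',\Ad)$ is finite and positive as well.

Choose the $\varphi_v$ so that $I_v(\varphi_v,\varphi_v)\neq0$. Then the right side of
\eqref{main} is non-zero, because $\Sigma(\sigma)$ contains $\sigma$. Therefore
$W(\varphi_\pi)\ne0$ for some cuspidal lift $\pi$ of $\sigma$. This completes the proof
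of Theorem~\ref{thm1}. \qed

\begin{thebibliography}{BLZZ}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers},
Ast\'erisque 100 (1982).

\bibitem[BZ]{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Induced representations of
reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[BPC]{BPC} R.~Beuzart-Plessis and P.-H.~Chaudouard, \emph{The global
Gan--Gross--Prasad conjecture for unitary groups II. From Eisenstein series to Bessel
periods}, arXiv:2302.12331.

\bibitem[BCZ]{BCZ} R.~Beuzart-Plessis, P.-H.~Chaudouard and M.~Zydor, \emph{The global
Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math.
IH\'ES 135 (2022).

\bibitem[BLZZ]{BLZZ} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang and X.~Zhu, \emph{Isolation of
cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of
Math. 194 (2021).

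\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches
of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian},
Adv. Theor. Math. Phys. 23 (2019).

\bibitem[BG]{BG} A.~Braverman and D.~Gaitsgory, \emph{Crystals via the affine
Grassmannian}, Duke Math. J. 107 (2001).

\bibitem[Ca]{Ca} W.~Casselman, \emph{Introduction to the theory of admissible
representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[CS]{CS} W.~Casselman and J.~Shalika, \emph{The unramified principal series of
$p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980).

\bibitem[CL]{CL} R.~Cluckers and F.~Loeser, \emph{Constructible exponential functions,
motivic Fourier transform and transfer principle}, Ann. of Math. 171 (2010).

\bibitem[FM]{FM} M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags I. Case of
global curve $\mathbb P^1$}, Amer. Math. Soc. Transl. Ser.~2, 194 (1999).

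\bibitem[Fl]{Fl} Y.~Flicker, \emph{Distinguished representations and a Fourier summation
formula}, Bull. Soc. Math. France 120 (1992).

\bibitem[Fr]{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci.
\'Ecole Norm. Sup. 31 (1998).

\bibitem[FS]{FS} J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of
automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311
(1998).

\bibitem[II]{II} A.~Ichino and T.~Ikeda, \emph{On the periods of automorphic forms on
special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19
(2010).

\bibitem[ILM]{ILM} A.~Ichino, E.~Lapid and Z.~Mao, \emph{On the formal degrees of
square-integrable representations of odd special orthogonal and metaplectic groups},
Duke Math. J. 166 (2017).

\bibitem[Ja]{Ja} H.~Jacquet, \emph{Kloosterman identities over a quadratic extension},
Ann. of Math. 160 (2004).

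\bibitem[JY]{JY} H.~Jacquet and Y.~Ye, \emph{Une remarque sur le changement de base
quadratique}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem[KK04]{KK04} H.~Kim and M.~Krishnamurthy, \emph{Base change lift for odd unitary
groups}, Functional analysis VIII, Various Publ. Ser. (Aarhus) 47 (2004).

\bibitem[KK05]{KK05} H.~Kim and M.~Krishnamurthy, \emph{Stable base change lift from
unitary groups to $\GL_n$}, Int. Math. Res. Pap. (2005).

\bibitem[LM15]{LM15} E.~Lapid and Z.~Mao, \emph{A conjecture on Whittaker--Fourier
coefficients of cusp forms}, J. Number Theory 146 (2015).

\bibitem[LM17]{LM17} E.~Lapid and Z.~Mao, \emph{On an analogue of the Ichino--Ikeda
conjecture for Whittaker coefficients on the metaplectic group}, Algebra Number Theory
11 (2017).

\bibitem[LMM]{LMM} E.~Lapid, Z.~Mao and K.~Morimoto, \emph{Whittaker coefficients of
cuspidal representations of symplectic and even orthogonal groups}, arXiv:2612.17567.

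\bibitem[LR]{LR} E.~Lapid and J.~Rogawski, \emph{Periods of Eisenstein series: the
Galois case}, Duke Math. J. 120 (2003).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and
Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[Mo]{Mo} K.~Morimoto, \emph{On Ichino--Ikeda type formula of Whittaker periods
for unitary groups}, arXiv preprint, March 2024.

\bibitem[Ng]{Ng} B.~C.~Ng\^o, \emph{Le lemme fondamental de Jacquet et Ye en
caract\'eristique positive}, Duke Math. J. 96 (1999).

\bibitem[Pr]{Pr} D.~Prasad, \emph{A `relative' local Langlands correspondence},
arXiv:1512.04347.

\bibitem[Ra]{Ra} D.~Ramakrishnan, \emph{A mild Tchebotarev theorem for $\GL(n)$},
J. Number Theory 146 (2015).

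\bibitem[Sh]{Sh} F.~Shahidi, \emph{Eisenstein series and automorphic $L$-functions},
Amer. Math. Soc. Colloq. Publ. 58, 2010.

\end{thebibliography}
\end{document}
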